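\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}\newcommand{\FF}{\mathbb F}
\newcommand{\EE}{\mathbb E}\newcommand{\XX}{\mathbb X}\newcommand{\BB}{\mathbb B}
\newcommand{\cC}{\mathcal C}\newcommand{\cR}{\mathcal R}\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}\newcommand{\cW}{\mathcal W}
\newcommand{\fg}{\mathfrak g}\newcommand{\fk}{\mathfrak k}\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}\newcommand{\fa}{\mathfrak a}\newcommand{\fm}{\mathfrak m}
\newcommand{\fj}{\mathfrak j}\newcommand{\fe}{\mathfrak e}\newcommand{\so}{\mathfrak{so}}
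\newcommand{\sM}{\mathsf M}\newcommand{\sQ}{\mathsf Q}

\title{Fourier transforms along lines and the Segal--Bargmann transform for minimal representations of non-Hermitian Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the Segal--Bargmann transform and the unitary inversion operator for the minimal representations of linear non-Hermitian simple Lie groups, real and complex, including all non-compact forms of $E_8$. The common source of the formulas is that the Schr\"odinger model is a Fourier transform along a family of projective lines in a flag variety. This gives a closed generating function for all $K$-finite vectors and an explicit unitary operator onto the Brylinski--Kostant model. An explicit renormalization turns that model into a Fock space with a positive weight. We determine the full distribution kernel of the inversion in every Schr\"odinger model of a minimal representation of these groups on a Jordan cone. In all cases the kernel of a generic group element is, off an explicit hypersurface, a Bessel function of a $2\times2$ matrix.
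\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Two explicit unitary operators organize the analysis of the Weil representation. The Segal--Bargmann transform identifies $L^2(\RR^n)$ with the Fock space. The Fourier transform, together with the elementary action of a parabolic subgroup, generates the action of the whole group. Hilgert, Kobayashi, M\"ollers and \O rsted \cite{HKMO} showed that both operators have counterparts with Bessel kernels for the minimal representations of Hermitian groups of tube type. M\"ollers \cite{Mo} extended this to scalar highest weight modules. These constructions depend on the highest weight structure.

Most minimal representations are not highest weight modules. They still have a Schr\"odinger model on a real manifold $\Xi$ \cite{KS,To,DS,KO,HKM,Fr}, and a Fock model on the minimal nilpotent $K_\CC$-orbit $\XX$ \cite{BK,AF}. However, three pieces of the classical theory have been missing:
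\begin{itemize}
\item an explicit operator between the two models;
\item a positive weight defining the norm of the Fock model;
\item the kernel of the unitary inversion operator.
\end{itemize}
The first two gaps are pointed out in the introduction of \cite{HKMO}. The third is Kobayashi's Problem~2.5 in \cite{Ko}. Among real non-Hermitian groups it has been solved for $O(p,q)$, in the memoir \cite{KM}.

We supply all three by one method. We pass through a third model, consisting of homogeneous functions on a cone of highest weight vectors, in which both the group action and the $K$-finite vectors are elementary. The main point is that the passage from this model to $L^2(\Xi)$ is an integral in a single variable.

Let $\FF=\RR$ or $\CC$, $d=\dim_\RR\FF$ and $\psi(t)=e^{i\operatorname{Re}t}$. Each row of the table in the Appendix specifies a simple group $G$ over $\FF$, a finite-dimensional $G$-module $\EE$ with an invariant bilinear form $B$, and numbers $m,k,a,b,c$. Put
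\[
\chi(t)=|t|^{dm}\operatorname{sgn}(t)^k,\qquad \sigma=\tfrac12(dm+k),\qquad \nu=\sigma-\tfrac d2,
\]
where $k=0$ if $\FF=\CC$. The minimal representation $(\pi,\cH)$ is realized on functions $u$ on the cone $\cC\subset\EE$ of highest weight vectors with $u(t\xi)=\chi(t)^{-1}u(\xi)$. The rows are of two types. In type (Ab), $\Xi$ is the cone of rank one elements of a Jordan algebra. In type (He), which contains $E_8$, it is attached to a Heisenberg group.

\subsection*{The Schr\"odinger model}
Every $x\in\Xi$ determines vectors $\xi_0(x),\xi_1(x)$ that span a plane in $\cC\cup\{0\}$. We write $\xi(x,t)=\xi_0(x)+t\xi_1(x)$.

\begin{thmalph}[Theorems \ref{t:planch} and \ref{t:poisson}]
The transform
\[
\cR u(x)=\int_\FF u(\xi(x,t))\,\psi(t)\,dt
\]
extends to a unitary isomorphism $\cH\to L^2(\Xi,\mu)$. Its inverse is, up to a constant $\kappa\neq0$, the integral operator with kernel
\[
P(\xi,x)=\chi\big(B(\xi,\xi_1(x))\big)^{-1}\,\psi\!\left(\frac{B(\xi,\xi_0(x))}{B(\xi,\xi_1(x))}\right).
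\]
\end{thmalph}

\subsection*{The Fock space}
The Brylinski--Kostant space $\cF(\XX)$ consists of holomorphic functions of $z\in\XX$. If $k>0$ they also depend, homogeneously of degree $k$, on an auxiliary null vector $v$. The reproducing kernel is $\langle v,v'\rangle^k\,{}_1F_2(c;a,b;\langle z,z'\rangle)$.

\begin{thmalph}[Theorem \ref{t:fock}]
Let $D$ multiply functions of degree $n$ in $z$ by $(2c-2)_n/(c-1)_n$. Then $D$ maps $\cF(\XX)$ unitarily onto the space $\cF_+(\XX)$ of all such holomorphic functions that are square integrable for an explicit positive weight. The weight is an average of K-Bessel functions.
\end{thmalph}

\subsection*{The Segal--Bargmann transform}
Let $(\ ,\ )$ be the $K$-invariant scalar product on $\EE$. For small $z\in\XX$ form the $2\times2$ matrix $\sQ_{il}=(e^{-2z}\xi_i(x),\xi_l(x))$, $i,l\in\{0,1\}$, and set
\begin{multline*}
\cW(x;v,z)=\frac{2^{1-2\nu}\pi^{d/2}}{\Gamma(\sigma)\,\sQ_{11}^{\sigma}}\,
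\Big((v,\xi_0(x))+i(v,\xi_1(x))\,\partial_s\Big)^k\\
\times s^{2\nu}\exp\!\Big(is\,\frac{\sQ_{01}+\sQ_{10}}{2\sQ_{11}}\Big)\,
\widetilde K_\nu\Big(s\,\frac{\sqrt{\det\sQ}}{\sQ_{11}}\Big)\bigg|_{s=1}.
\end{multline*}

\begin{thmalph}[Theorem \ref{t:SB}]
The Taylor coefficients of $\overline{\cW}$ at $z=0$ span the $K$-finite vectors of $L^2(\Xi,\mu)$. The integral operator $\BB$ with kernel
\[
\BB(x;v,z)=\frac1{2\pi i}\oint_{|\tau|\gg|z|}{}_2F_2(1,c;a,b;\tau)\,\cW(x;v,z/\tau)\,\frac{d\tau}\tau
\]
is a unitary intertwining operator from the Schr\"odinger model onto $\cF(\XX)$. Replacing ${}_2F_2$ by ${}_3F_3(1,c,2c-2;a,b,c-1;\tau)$ gives the unitary operator $D\BB$ onto $\cF_+(\XX)$.
\end{thmalph}

\subsection*{The unitary inversion operator}
Consider the Bessel distribution on $\FF$
\[
\Phi(s)=\int_\FF\chi(t)^{-1}\psi(t+s/t)\,dt .
\]
It is evaluated in Proposition \ref{p:Phi}.

\begin{thmalph}[Theorems \ref{t:inv} and \ref{t:kernel}]
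\begin{enumerate}
\item[(1)] In type (Ab) the conformal inversion acts on $L^2(\Xi,\mu)$ by the distribution kernel $\kappa\,\Phi(x\cdot y)$, where $x\cdot y$ is the trace form of the Jordan algebra.
\item[(2)] In both types let $g\in G$ and $\sM_{il}=B(g^{-1}\xi_i(x),\xi_l(y))$. On the set where $\sM_{11}\det\sM\ne0$, the kernel of $\pi(g)$ is
\[
\kappa\;\chi(\sM_{11})^{-1}\;\psi\Big(\frac{\sM_{10}-\sM_{01}}{\sM_{11}}\Big)\;\Phi\Big(\frac{\det\sM}{\sM_{11}^2}\Big).
\]
\end{enumerate}
\end{thmalph}

For $O(p,q)$, part (1) is a short proof of the formula of Kobayashi and Mano, including its delta function terms.

\subsection*{Scope and related works}
By Tamori's classification \cite{Ta}, the table contains every minimal representation of a linear non-Hermitian simple group, except the odd half of the Weil representation of $Sp(r,\CC)$. (Type $A$ is excluded from the definition of minimality.) We do not treat the non-linear covers for $\mathfrak f_{4(4)}$ and $\so(2l,3)$. In type (He) the singular part of the kernel is described by the iterated integral \eqref{e:iter}, not in closed form.

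We take as known the existence of the representations and their embedding into degenerate principal series (Fact \ref{f:min}). The kernel $P$ corresponds to the Fourier transform of \cite{DS,KO} in type (Ab), and to the Heisenberg Fourier transform of \cite{Fr} in type (He). The functions $\cW(x;v,0)$ were computed by other methods in \cite{DS,KO,KPW,KP,Fr}. A Bargmann transform for $SL(n,\RR)$ is due to Achab \cite{Ac}.

For the wave equation, $\cR$ is the Fourier transform of Friedlander's radiation field. Integrals over small Bruhat cells also underlie Weissman's Fourier--Jacobi map \cite{We}, and our use of two subgroups that generate $G$ follows \cite{KS}. Formulas of the shape of Theorem D(1) were found for quadrics over general local fields \cite{GHL}, and over $p$-adic fields for orthogonal groups \cite{GK} and for $E_7$ \cite{GG}. To our knowledge Theorems B, C and D(2), and the archimedean formula D(1) beyond quadrics and the Weil representation, are new.

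\medskip\noindent{\bf Notation:} $dt$ is Lebesgue measure on $\FF$, $|t|$ is the ordinary absolute value, and $(a)_n=a(a+1)\cdots(a+n-1)$.

\section{The Schr\"odinger model as a Fourier transform along lines}

After fixing the notation, we attach a line to each point of $\Xi$ and prove Theorem A.

\subsection{Minimal representations}
Let $G$ be the group of $\FF$-points of the simply connected group with Lie algebra $\fg$, and let $\fg=\fk+\fp$ be a Cartan decomposition. The module $\EE$ has a fundamental highest weight $\varpi$. Let $\xi_\infty$ be a highest weight vector, $\cC=G\xi_\infty$, and let $Q=LN$ be the stabilizer of $\FF\xi_\infty$. In type (Ab), $\fn$ is abelian and is a Jordan algebra of rank $r$. In type (He), $\EE=\fg$ and $\fn$ is a Heisenberg algebra.

The scalar product $(\ ,\ )$ on $\EE$ makes $\fp$ self-adjoint, and $|\xi_\infty|=1$. If $\FF=\RR$ we extend it bilinearly to $\EE_\CC$. If $\FF=\CC$ it is Hermitian, and we identify $\fp_\CC$ with $\fg$. In both cases $(e^{-2z}\xi,\eta)$ is holomorphic in $z\in\fp_\CC$.

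The group acts by $\pi(g)u(\xi)=u(g^{-1}\xi)$ on
\[
I=\{u\in C^\infty(\cC):u(t\xi)=\chi(t)^{-1}u(\xi)\text{ for }t\in\FF^\times\}.
\]
When $k>0$, let $\EE'\subset\EE_\CC$ be $\CC^q$ for $\so(p,q)$, and the ideal $\mathfrak{sl}(2,\CC)$ of $\fk_\CC$ in type (He) (the short one for $\fg_{2(2)}$). For a null vector $v\in\EE'$ put
\[
u_v(\xi)=(v,\xi)^k|\xi|^{-2\sigma}\in I .
\]
When $k=0$ the symbol $v$ is to be ignored. The $u_v$ span a $K$-type $V_0$. Let $\mu_0$ be its highest weight, and $\beta$ that of $\fp_\CC$.

\begin{fact}\label{f:min}
\begin{enumerate}
\item[(1)] The closed invariant subspace $\pi^\infty\subset I$ generated by $V_0$ is the space of smooth vectors of an irreducible unitary representation $(\pi,\cH)$, annihilated by the Joseph ideal. Its $K$-types are the modules $V_n$ of highest weight $\mu_0+n\beta$, $n\ge0$. Each occurs once, and $\fp_\CC V_n\subset V_{n-1}\oplus V_{n+1}$.
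\item[(2)] In type (Ab), $\pi|_N$ is multiplicity free, and its spectral measure is carried by the $L$-orbit of rank one elements.
\end{enumerate}
\end{fact}

For type (Ab) see \cite{DS,KO,HKM}. For the real groups of type (He) see \cite{Fr}, and \cite{BK} for the $K$-types. For complex groups the Joseph ideal $\mathcal J$ is the annihilator of the simple module of highest weight $-m\varpi$ \cite{Jo}, so the spherical vector of $I$ generates the bimodule $U(\fg)/\mathcal J$. This bimodule is unitary, and it is the sum of the modules whose highest weights are the multiples of the highest root \cite{Ga,AB}.

\subsection{Lines}
Suppose that $\xi_0,\xi_1$ span a plane in $\cC\cup\{0\}$, and let $u\in I$. The function $\phi(t)=u(\xi_0+t\xi_1)$ equals $\chi(t)^{-1}u(\xi_1+\xi_0/t)$ for $t\ne0$. Hence it is a symbol of order $-dm<0$, that is, $\partial^\alpha\phi=O((1+|t|)^{-dm-|\alpha|})$. For $\lambda\neq0$ we define $\int\phi(t)\psi(\lambda t)\,dt$ by integration by parts. It depends continuously on $u$. As a function of $\lambda$ it decays rapidly at infinity and, by a dyadic decomposition, is $O(|\lambda|^{\varepsilon-d})$ at $0$ for some $\varepsilon>0$. So Fourier inversion holds for $\phi$.

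We now define a subgroup $S\subset G$, an abelian normal subgroup $A=\exp\fa$ of $S$, and an $S$-orbit $\Xi\subset\fa^*$. For $x\in\Xi$ we define a pair $\xi_0(x),\xi_1(x)$ with
\begin{equation}\label{e:frame}
Y\xi_0(x)=x(Y)\,\xi_1(x),\qquad Y\xi_1(x)=0\qquad(Y\in\fa).
\end{equation}

\subsubsection*{Type (Ab)}
Take $S=Q$ and $A=N$. Identify the opposite nilradical $\overline\fn$ with $\fn^*$ by $[Y,x]\xi_\infty=x(Y)\xi_\infty$. Let $\Xi\subset\overline\fn$ be the $L$-orbit of rank one elements. It is stable under $\FF^\times$. Put
\[
\xi_0(x)=x\,\xi_\infty,\qquad \xi_1(x)=\xi_\infty .
\]
These vectors span the standard module of the root subgroup $SL(2,\FF)$ attached to $x$, so the plane lies in $\cC\cup\{0\}$. Let $j\in K$ represent the conformal inversion, which exchanges $\fn$ and $\overline\fn$. We put $\xi_o=j^{-1}\xi_\infty$ and normalize $B(\xi_o,\xi_\infty)=1$.

\subsubsection*{Type (He)}
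The algebra $\fg$ contains a subalgebra $\mathfrak{sl}(3,\FF)$ generated by long root vectors and stable under the Cartan involution. Its matrix units $e_{il}$ satisfy $e_{13}=\xi_\infty$ and $B(e_{il},e_{li})=1$. We have Freudenthal's decomposition
\[
\fg=\mathfrak{sl}(3,\FF)\oplus\mathfrak z\oplus\bigoplus_{i=1}^3(\fj_i\oplus\fj_i^*).
\]
Here $\mathfrak z$ is the centralizer, the $\fj_i$ (weight $\epsilon_i$) form a sum of standard modules, and the $\fj_i^*$ form its dual. Then $\fn=\Lambda\oplus\Lambda'\oplus\FF e_{13}$, with the Lagrangians
\[
\Lambda=\FF e_{12}\oplus\fj_1,\qquad\Lambda'=\FF e_{23}\oplus\fj_3^* .
\]
In every row $\dim\Lambda=6m-2$. The spaces $\Lambda$ and $\Lambda'$ centralize $e_{32}$ and $e_{21}$, respectively.

Put $\fa=\Lambda\oplus\FF e_{13}$, $h(\tau)=\operatorname{diag}(1,\tau,\tau^{-1})$ and $S=h(\FF^\times)N$. Let $x_0\in\fa^*$ be the coefficient of $e_{13}$. The orbit $\Xi=Sx_0=\{x:x(e_{13})\neq0\}$ is isomorphic to $S/A$. We parametrize it by $(\lambda,y)\mapsto e^yh(\lambda^{-1})x_0$, with $\lambda\in\FF^\times$ and $y\in\Lambda'$. Lebesgue measure on $\fa^*$ is then a multiple of $|\lambda|^{d\dim\Lambda}d\lambda\,dy$. The pair $(e_{32},e_{12})$ satisfies \eqref{e:frame} for $x_0$. Translating it, we set
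\[
\xi_0(\lambda,y)=\lambda^2e^ye_{32},\qquad \xi_1(\lambda,y)=\lambda\,e^ye_{12}.
\]

We also need a larger group. Let $R$ be the semidirect product of the $SL(2,\FF)$ generated by $e_{23},e_{32}$ with $\exp(\fa\oplus\fj_2^*\oplus\fj_3^*)$. It contains $S$, normalizes $\fa$, and preserves Lebesgue measure on $\fa^*$. Its subgroup $R_0=\exp(\FF e_{32}\oplus\fj_2^*)$ fixes $e_{32}$ and $e_{12}$. The Bruhat decomposition of $SL(2,\FF)$ shows that $SR_0$ is open and dense in $R$, and that for fixed $g\in R$ we have $gs\in SR_0$ for almost all $s\in S$. Consequently, for almost all $x$,
\begin{equation}\label{e:Rframe}
g\xi_1(x)=\xi_1(gx),\qquad g\xi_0(x)\in\xi_0(gx)+\FF\xi_1(gx).
\end{equation}

\subsection{The Plancherel formula}
Define $\cR$ as in Theorem A. By \eqref{e:frame},
\begin{equation}\label{e:mult}
\cR(\pi(e^Y)u)(x)=\psi(x(Y))\,\cR u(x)\qquad(Y\in\fa).
\end{equation}
Up to a non-zero factor, $\cR u(\lambda x)$ is the Fourier transform at $\lambda$ of $u$ along the line of $x$. So $\cR u=0$ if and only if $u$ vanishes on all the lines of the family. In particular $\cR\ne0$ on the $G$-invariant space $\pi^\infty$.

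In type (He) let $M$ be the connected subgroup with Lie algebra $\fm=[\mathfrak l,\mathfrak l]$, and write
\[
T_\lambda u(y)=\int_\FF u(e^ye^{te_{13}}e_{32})\,\psi(\lambda t)\,dt=\chi(\lambda)^2|\lambda|^{-d}\,\cR u(\lambda,y).
\]

\begin{lemma}\label{l:weil}
Assume type (He).
\begin{enumerate}
\item[(1)] $T_\lambda$ maps $\pi^\infty$ continuously into the Schwartz space $\mathcal S(\Lambda')$. It intertwines $N$ with a Schr\"odinger representation, and the universal cover of $M$ with the corresponding Weil representation $\omega_\lambda$.
\item[(2)] $\cR$ is injective on $\pi^\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The group $\exp\Lambda'$ acts on $T_\lambda u$ by translations, and $A$ acts by \eqref{e:mult}. This is the Schr\"odinger representation. By moderate growth, $|T_\lambda u(y)|\le(1+|y|)^{l}p(u)$ for some $l$ and some continuous seminorm $p$. The algebra $U(\fn)$ acts by all differential operators with polynomial coefficients, and the same bound, with the same $l$, applies to $\pi(U(\fn))u$. Hence $T_\lambda u$ is a Schwartz function, depending continuously on $u$.

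For $T\in\fm$ let $q(T)\in U(\fn)$ be the symmetrized quadratic expression in $\Lambda\oplus\Lambda'$ such that $e_{13}T-q(T)$ commutes with $\fn$. Then $e_{13}^{-1}q(T)$ acts in the Schr\"odinger representation as $d\omega_\lambda(T)$. If $T$ is a highest root vector of $\fm_\CC$, then $e_{13}T-q(T)$ is a highest weight vector in the enveloping algebra. Its weight is not a multiple of the highest root, so it lies in $\mathcal J$. By $\fm$-equivariance this holds for all $T$. (For $\FF=\CC$, argue in each of the two simple ideals of the complexification.) Thus $T_\lambda\pi(T)=d\omega_\lambda(T)T_\lambda$. Both representations are smooth, so this identity integrates.

(2) The kernel of $\cR$ is $\bigcap_\lambda\ker T_\lambda$. It is closed, and $M$-invariant by (1). It is also the space of $u$ that vanish on $S\Pi$, where $\Pi$ is the span of $e_{32},e_{12}$ with $0$ removed. Since $S\Pi=SR_0\Pi$ is dense in $R\Pi$, the kernel is $R$-invariant. The groups $M$ and $R$ generate $G$, because $\fm$ and $e_{32}$ generate a subalgebra containing $\overline\fn$, and $\fn$ lies in the Lie algebra of $R$. As $\cR\neq0$, irreducibility gives the claim.
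\end{proof}

\begin{theorem}\label{t:planch}
There is a positive measure $\mu$ on $\Xi$, transforming by a character under $S$, such that $\cR$ extends to a unitary isomorphism $\cH\to L^2(\Xi,\mu)$. In type (He), $\mu$ is a Lebesgue measure on $\fa^*$. Moreover $C_c^\infty(\Xi)\subset\cR\pi^\infty$.
\end{theorem}

\begin{proof}
The spectral measure of $A$ is carried by $\Xi$. In type (Ab) this is Fact \ref{f:min}. In type (He) it holds because $\exp(\FF e_{13})$ has no fixed vectors, by the Howe--Moore theorem. By Mackey's theorem, $\cH$ is the space of $L^2$-sections of an $S$-homogeneous Hilbert bundle over $\Xi$, on which $A$ acts by multiplication. A vector $u\in\pi^\infty$ becomes a smooth section $\tilde u$ \cite{Po}.

Let $\varphi\in C_c^\infty(\Xi)$. Extend it to an element of $C_c^\infty(\fa^*)$ and write it as the Fourier transform of a Schwartz function $\check\varphi$. The operator $[\varphi]=\int_\fa\check\varphi(Y)\pi(e^Y)\,dY$ preserves $\pi^\infty$, by moderate growth. It multiplies both $\tilde u$ and $\cR u$ by $\varphi$.

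Let $u_1,u_2\in\pi^\infty$. In type (He), the vector $[\varphi\,\cR u_2]u_1-[\varphi\,\cR u_1]u_2$ is killed by $\cR$, so it is zero by Lemma \ref{l:weil}. In type (Ab) the bundle has rank one. After trivializing it locally, the vector $[\varphi\tilde u_2]u_1-[\varphi\tilde u_1]u_2$ has zero section, so it is zero. In both cases we conclude that
\[
\cR u_2(x)\,\tilde u_1(x)=\cR u_1(x)\,\tilde u_2(x)\qquad(x\in\Xi).
\]
Fix $x_0\in\Xi$. Since $\cR\ne0$ and $S$ is transitive, we can choose $u_1$ with $\cR u_1(x_0)=1$. Then $\tilde u(x_0)=\cR u(x_0)\,\tilde u_1(x_0)$ for all $u$. Translating by $S$ and using the density of $\pi^\infty$, we see that the bundle has rank one, and that $\cR u$ is the coordinate of $\tilde u$ in a nowhere vanishing frame. This proves the unitarity of $\cR$.

The group $S$ acts on $|\cR u|$ geometrically, up to a character, so $\mu$ transforms by a character. In type (He) this character is trivial, and $\mu$ is the invariant measure. Finally, the vectors $[\varphi]\pi(s)u_1$ and a partition of unity yield all of $C_c^\infty(\Xi)$. They also show that $\cR^{-1}:C_c^\infty(\Xi)\to\pi^\infty$ is continuous.
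\end{proof}

From now on we identify $\cH$ with $L^2(\Xi,\mu)$.

\subsection{The Poisson transform}
Let $\cC^\circ$ be the set of $\xi\in\cC$ for which $x\mapsto B(\xi,\xi_1(x))$ is not identically zero. Its complement is a linear section of $\cC$. By the Bruhat decomposition, $\cC^\circ=\FF^\times N\xi_o$ in type (Ab). In type (He), $\xi\in\cC^\circ$ means that $B(\xi,\cdot)$ does not vanish on the span of $e_{12},e_{13}$. Moving $\xi$ by $SL(2,\FF)\subset R$ into the open cell $\FF^\times Ne_{31}$, we find $\cC^\circ=\FF^\times Re_{21}$.

\begin{theorem}\label{t:poisson}
There is a constant $\kappa\neq0$ such that, for $\xi\in\cC^\circ$ and $f=\cR u$,
\begin{equation}\label{e:poisson}
u(\xi)=\kappa\int_\Xi P(\xi,x)f(x)\,d\mu(x).
\end{equation}
In type (Ab) this holds for all $u\in\pi^\infty$ with $f\in L^1(\mu)$. In type (He) it holds for all $u\in\pi^\infty$, as an iterated integral: one integrates first over the affine hyperplanes $B(\xi,\xi_1(x))=\mathrm{const}$, and the remaining integral converges absolutely. In type (He),
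\[
|\kappa|\,d\mu=(2\pi)^{-3dm}|\lambda|^{d\dim\Lambda}\,d\lambda\,dy,
\]
with $dy$ the Euclidean measure.
\end{theorem}

\begin{proof}
\emph{Type (Ab).} For $l\in L$ write $l\xi_\infty=\varpi(l)\xi_\infty$. Then $\pi(l)f(x)=\chi(\varpi(l))f(l^{-1}x)$. Since $\pi(l)$ is unitary and $\chi$ is real, the distribution $f\mapsto\int f\,d\mu$ transforms under $\pi(l)$ by $\chi(\varpi(l))^{-1}$. So does $f\mapsto u(\xi_o)$. As $L$ is transitive on $\Xi$, we get $u(\xi_o)=\kappa\int f\,d\mu$ for $f\in C_c^\infty(\Xi)$. Now $P(e^Y\xi_o,x)=\psi(-x(Y))$, so \eqref{e:mult} gives \eqref{e:poisson} for such $f$. The density of $\cC^\circ$ shows that $\kappa\neq0$.

For $f\in L^1(\mu)$, take $\varphi\in C_c^\infty(\fa^*)$ equal to $1$ near $0$, and multiply $f$ by $\varphi(\varepsilon x)-\varphi(x/\varepsilon)$. This convolves $Y\mapsto u(e^Y\xi_o)$ with an approximate identity minus an average over a region of size $1/\varepsilon$. That function is continuous and vanishes at infinity, so we may let $\varepsilon\to0$.

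\emph{Type (He).} The long restricted roots of $e_{32}$ and $e_{21}$ are conjugate under the Weyl group of $M$. Choose $w\in K\cap M$ with $we_{32}\in\FF^\times e_{21}$. By Lemma \ref{l:weil}, the functional
\[
u\mapsto\int u(e^{te_{13}}e_{21})\psi(\lambda t)\,dt
\]
is, up to a factor of modulus one, $(\omega_\lambda(w^{-1})T_\lambda u)(0)$. The element $w$ is orthogonal on $\Lambda\oplus\Lambda'$ and maps $\Lambda$ to $\Lambda'$. So this equals $C(\lambda)\int_{\Lambda'}T_\lambda u\,dy$, where $C$ is continuous and $|C(1)|=(2\pi)^{-d\dim\Lambda/2}$.

Next, $B(e_{21},\xi_1(\lambda,y))=\lambda$. Also $B(e_{21},\xi_0(\lambda,y))=0$, because $e^ye_{32}$ has no component of degree $3$ for the grading by $\operatorname{diag}(2,-1,-1)$. Hence $P(e_{21},x)=\chi(\lambda)^{-1}$. Fourier inversion on the line through $e_{21}$ now gives
\[
u(e_{21})=\int_{\FF^\times}\kappa(\lambda)\Big(\int_{\Lambda'}P(e_{21},x)f(x)\,dy\Big)|\lambda|^{d\dim\Lambda}\,d\lambda .
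\]
Here $\kappa(\lambda)$ is continuous, $|\kappa(1)|=(2\pi)^{-d(1+\dim\Lambda/2)}=(2\pi)^{-3dm}$, and the outer integral converges absolutely. On $C_c^\infty(\Xi)$ the functionals $u(e_{21})$ and $\int P(e_{21},\cdot)f\,d\mu$ transform by the same character of $h(\FF^\times)$. This group is transitive on the values of $\lambda$, so $\kappa(\lambda)$ is constant. This proves \eqref{e:poisson} at $e_{21}$.

Replacing $\xi_0$ by $\xi_0+s\xi_1$ multiplies the line integral by $\psi(-s)$ and $P$ by $\psi(s)$. So the product $Pf$ is unchanged. By \eqref{e:Rframe} and the $R$-invariance of $\mu$, the formula extends to $\FF^\times Re_{21}$.
\end{proof}

\section{The Fock space}

We compute the norms of the $K$-types and then prove Theorem B.

\subsection{Norms of the $K$-types}
Let $(\cdot|\cdot)$ be the real invariant form on $\fg$ that is positive on $\fp$, scaled so that $(\beta,\beta)=2$. Put $\langle z,z'\rangle=(z|\bar z')$ on $\fp_\CC$ and $\langle v,v'\rangle=(v,\bar v')$ on $\EE'$. We scale the norm of $\cH$ so that $\langle u_v,u_{v'}\rangle=\langle v,v'\rangle^k$.

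Let $\XX\subset\fp_\CC$ be the cone of highest weight vectors. Let $\widetilde\XX$ be the set of pairs $(v,z)$ of highest weight vectors in $\EE'$ and $\fp_\CC$ for a common Borel subalgebra of $\fk_\CC$. Thus $\widetilde\XX=\XX$ if $k=0$. The set $\widetilde\XX$ is stable under complex conjugation. For $(v,z)\in\widetilde\XX$ we have $zv=0$, and $\pi(z)^nu_v$ is a highest weight vector of $V_n$.

For $Y\in\fp_\CC$ write $\pi(Y)=Y^++Y^-$ with $Y^\pm V_n\subset V_{n\pm1}$. The map $Y\otimes u\mapsto Y^+u$ from $\fp_\CC\otimes V_n$ to $V_{n+1}$ is $\gamma_n^{1/2}$ times a partial isometry, for some $\gamma_n>0$. Its initial space is the Cartan component. Therefore
\begin{equation}\label{e:raise}
\langle Y^+u,\pi(z)^{n+1}u_v\rangle=\gamma_n\langle Y,z\rangle\,\langle u,\pi(z)^nu_v\rangle\qquad(u\in V_n).
\end{equation}
With $\Gamma_n=\gamma_0\cdots\gamma_{n-1}$, induction gives
\begin{equation}\label{e:gram}
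\langle\pi(z)^nu_v,\pi(z')^nu_{v'}\rangle=\Gamma_n\langle v,v'\rangle^k\langle z,z'\rangle^n .
\end{equation}

The first formula below is due to Brylinski and Kostant \cite{BK} for real groups; see \cite{AB} for complex groups. We include a uniform derivation.

\begin{proposition}\label{p:norm}
With $a,b,c$ as in the table,
\[
\Gamma_n=\frac{n!\,(a)_n(b)_n}{(c)_n},\qquad
\Gamma_n\frac{\dim V_n}{\dim V_0}=\frac{(2c-2)_n(2c-1-a)_n(2c-1-b)_n}{(c-1)_n}.
\]
\end{proposition}

\begin{proof}
Let $(X_i)$ be an orthonormal basis of $\fp$, and put $\gamma_n'=\gamma_n\dim V_{n+1}/\dim V_n$. For a unit vector $u\in V_n$, Schur's lemma gives $\sum\|X_i^+u\|^2=\gamma'_n$ and $\sum\|X_i^-u\|^2=\gamma_{n-1}$.

Let $\Omega_\fp=\sum X_i^2$, and let $\Omega_\fk=\sum_j\Omega_j$ be the Casimir element of $\fk$, split over its simple ideals $\fk_j$. Denote the eigenvalues of $\Omega_\fk$ and $\Omega_j$ on $V_n$ by $\omega_n$ and $\omega_n^{(j)}$. The Casimir element $\Omega_\fp+\Omega_\fk$ acts on $I$ by $\Omega=d^2m(\varpi,m\varpi-2\rho)$, where long roots have squared length $2$. It acts on $\fg$ by $\varkappa=2dh^\vee$, with $h^\vee$ the dual Coxeter number. Let $\varkappa_j$ be the eigenvalue of $\Omega_j$ on $\fk_j$. Then
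\begin{equation}\label{e:cas}
\gamma_n'+\gamma_{n-1}=\omega_n-\Omega .
\end{equation}
For $Y\in\fk_j$ we have $\sum_iX_i[Y,X_i]=-\frac12\sum_i[X_i,[X_i,Y]]=-\frac12(\varkappa-\varkappa_j)Y$. Hence
\[
\sum_iX_i\Omega_\fk X_i=\Omega_\fp\big(\Omega_\fk+(\beta,\beta+2\rho_\fk)\big)-\sum_j(\varkappa-\varkappa_j)\Omega_j .
\]
The left side acts on $V_n$ by $-\omega_{n+1}\gamma'_n-\omega_{n-1}\gamma_{n-1}$. We eliminate $\gamma_n'$ by \eqref{e:cas}, and use $(\mu_0,\beta)=k$ and $c=1+\frac12(\mu_0+\rho_\fk,\beta)$. This gives
\begin{equation}\label{e:gamma}
8(n+c-1)\gamma_{n-1}=(4n+2k)(\omega_n-\Omega)-\sum_j(\varkappa-\varkappa_j)\,\omega_n^{(j)} .
\end{equation}

If $k=0$, all $\varkappa_j$ are equal and $\omega_n=2n(n+2c-2)$. The right side of \eqref{e:gamma} is then
\[
8n\big[(n+2c-2)\big(n-\tfrac14(\varkappa-\varkappa_j)\big)-\tfrac12\Omega\big].
\]
In the other rows the data are as follows.
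\[
\begin{array}{l|ll|ll}
&\omega_n^{(1)}&\omega_n^{(2)}&\varkappa-\varkappa_1&\varkappa-\varkappa_2\\\hline
\so(p,q)&n(n+p-2)&(n+k)(n+m)&2q&2p\\
\fe_{6(2)},\fe_{7(-5)},\fe_{8(-24)}&\frac12(n+2k)(n+2k+2)&\frac32n(n+4k+2)&12k+8&4k+8\\
\fg_{2(2)}&\frac16(3n+2)(3n+4)&\frac12n(n+2)&20/3&4
\end{array}
\]
In every row the right side of \eqref{e:gamma} factors as $8n(n+a-1)(n+b-1)$. For instance, for $\fe_{8(8)}$ the bracket is $(n+14)(n-8)+120=(n+4)(n+2)$. This proves the first formula.

Each $\omega_n^{(j)}$ is an even function of $n+c-1$. So \eqref{e:gamma} expresses $\gamma_{n-1}$ as $\frac12(\omega_n-\Omega)$ plus an odd function of $n+c-1$. By \eqref{e:cas}, $\gamma_n'$ is obtained from $\gamma_{n-1}$ by the substitution $n\mapsto2-2c-n$. That is,
\[
\gamma_n'=\frac{(n+2c-2)(n+2c-1-a)(n+2c-1-b)}{n+c-1},
\]
which is the second formula.
\end{proof}

\subsection{A positive weight}
Let $\mathcal O_k$ be the space of holomorphic functions on $\widetilde\XX$ that are homogeneous of degree $k$ in $v$. Let $\mathcal P_n$ be the subspace of degree $n$ in $z$. By the Borel--Weil theorem, $\mathcal P_n$ is irreducible of dimension $\dim V_n$ for $n\ge0$, and is zero for $n<0$. Every $F\in\mathcal O_k$ is therefore a locally uniformly convergent sum $\sum_{n\ge0}F_n$ with $F_n\in\mathcal P_n$.

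Let $\cF(\XX)\subset\mathcal O_k$ be the Hilbert space with reproducing kernel
\[
\sum_n\Gamma_n^{-1}\langle v,v'\rangle^k\langle z,z'\rangle^n=\langle v,v'\rangle^k\,{}_1F_2(c;a,b;\langle z,z'\rangle).
\]
In the Brylinski--Kostant model, $K$ acts geometrically on this space. An element $Y\in\fp_\CC$ acts by $\mathsf m_Y-\mathsf m_{\bar Y}^*$, where $\mathsf m_Y$ is multiplication by $(Y|z)$.

Let $w$ be the probability density on $(0,\infty)$ proportional to
\[
T\mapsto\int_0^1\big(s(1-s)\big)^{c-2}\,(T/s)^{2c-2-(a+b)/2}\,K_{a-b}\big(2\sqrt{T/s}\big)\,\frac{ds}s .
\]
Fix a pair of unit vectors $(v_*,z_*)\in\widetilde\XX$. We define $\cF_+(\XX)$ as the space of $F\in\mathcal O_k$ with
\[
\|F\|_+^2=\dim V_0\int_0^\infty\!\!\int_K|F(gv_*,\sqrt T\,gz_*)|^2\,dg\;w(T)\,dT<\infty .
\]

\begin{theorem}\label{t:fock}
The operator $D:\sum F_n\mapsto\sum\frac{(2c-2)_n}{(c-1)_n}F_n$ is a unitary isomorphism $\cF(\XX)\to\cF_+(\XX)$.
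\end{theorem}

\begin{proof}
In all rows $c>1$ and $2c-1>\max(a,b)$. The density $w$ is that of a product of three independent random variables: a Beta variable with parameters $(c-1,c-1)$, and Gamma variables with parameters $2c-1-a$ and $2c-1-b$. Its moments are
\[
w_n=\frac{(c-1)_n}{(2c-2)_n}\,(2c-1-a)_n(2c-1-b)_n .
\]
The $\mathcal P_n$ are inequivalent $K$-modules, so $\|F\|_+^2=\sum\|F_n\|_+^2$ for every $F\in\mathcal O_k$. The reproducing kernel of $\mathcal P_n\subset\cF(\XX)$ has the value $\Gamma_n^{-1}$ on the diagonal at $(v_*,z_*)$. Schur orthogonality and Proposition \ref{p:norm} give
\[
\|F_n\|_+^2=\frac{w_n\dim V_0}{\Gamma_n\dim V_n}\|F_n\|^2=\frac{(c-1)_n^2}{(2c-2)_n^2}\|F_n\|^2 .\qedhere
\]
\end{proof}

\section{The Segal--Bargmann transform}

The vectors $\pi(z)^nu_v$ have an algebraic generating function on $\cC$. Its restriction to a line is a power of a quadratic polynomial, so $\cR$ can be evaluated on it.

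\begin{lemma}\label{l:gen}
For $(v,z)\in\widetilde\XX$ with $|z|$ small, the series $\sum\pi(z)^nu_v/n!$ converges in $\pi^\infty$ to
\[
u_{v,z}(\xi)=(v,\xi)^k\,(e^{-2z}\xi,\xi)^{-\sigma}.
\]
Moreover $\int_\FF u_{v,z}(\xi(x,t))\psi(-t)\,dt=\cW(x;v,z)$. Equivalently, $\cR u_{v,z}(x)=\overline{\cW(x;\bar v,\bar z)}$.
\end{lemma}

\begin{proof}
For $Y\in\fp$ we have $\pi(e^Y)u_v(\xi)=(e^{-Y}v,\xi)^k(e^{-2Y}\xi,\xi)^{-\sigma}$. The right side extends to a holomorphic map from a neighbourhood of $0$ in $\fp_\CC$ to $I$. Its Taylor coefficients are $\pi(Y)^nu_v/n!$. Take $Y=z$ and use $zv=0$.

On the line, $(e^{-2z}\xi(x,t),\xi(x,t))=\sQ_{00}+t\sQ_{10}+\bar t\sQ_{01}+|t|^2\sQ_{11}$. If $\sQ$ is Hermitian and positive, this equals
\[
\sQ_{11}\big(|t+\sQ_{01}/\sQ_{11}|^2+\det\sQ/\sQ_{11}^2\big).
\]
By \eqref{e:K}, the integral of its $(-\sigma)$-th power against $\psi(-st)$, $s>0$, is the expression in the definition of $\cW$, before differentiation. Both sides are holomorphic on the convex set of matrices $\sQ$ with positive Hermitian part (symmetric ones if $\FF=\RR$). So the identity persists for small $z$, with branches fixed by continuity. If $k>0$, then $\FF=\RR$, and multiplication by $t$ corresponds to $i\partial_s$. The last assertion follows from $\overline{u_{\bar v,\bar z}}=u_{v,z}$.
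\end{proof}

\begin{theorem}\label{t:SB}
The Taylor coefficients of $\overline{\cW}$ at $z=0$ span the $K$-finite vectors of $L^2(\Xi,\mu)$. The kernel $\BB(\cdot\,;v,z)$ of Theorem C lies in $L^2(\Xi,\mu)$ for every $(v,z)\in\widetilde\XX$, and
\[
\BB f(v,z)=\int_\Xi\BB(x;v,z)f(x)\,d\mu(x)
\]
is a unitary isomorphism onto $\cF(\XX)$ that intertwines $\pi$ with the Brylinski--Kostant action. The kernel of $D\BB$ is as stated in Theorem C. In type (Ab),
\begin{equation}\label{e:kummer}
\BB(x;v,z)=\int_\FF u_v(\xi)\;{}_1F_1\Big(c;b;\frac{2(z\xi,\xi)}{|\xi|^2}\Big)\psi(-t)\,dt,\qquad\xi=\xi(x,t).
\end{equation}
\end{theorem}

\begin{proof}
The vectors $\pi(z)^nu_v$ span $V_n$, so the first claim follows from Lemma \ref{l:gen} and Theorem \ref{t:planch}. By Proposition \ref{p:norm}, $\sum n!\,\tau^n/\Gamma_n={}_2F_2(1,c;a,b;\tau)$, and this function is entire. Hence
\[
U_{v,z}:=\sum_n\frac{\pi(z)^nu_v}{\Gamma_n}=\frac1{2\pi i}\oint{}_2F_2(1,c;a,b;\tau)\,u_{v,z/\tau}\,\frac{d\tau}\tau
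\]
converges in $\pi^\infty$ for all $z$. By Lemma \ref{l:gen}, $\BB(x;v,z)=\overline{\cR U_{\bar v,\bar z}(x)}$. So the kernel is square integrable, and $\BB f(v,z)=\langle f,U_{\bar v,\bar z}\rangle$.

The vectors $U_{v,z}$ span a dense subspace of $\cH$. By \eqref{e:gram}, $\langle U_{\bar v',\bar z'},U_{\bar v,\bar z}\rangle$ is the reproducing kernel of $\cF(\XX)$. So $\BB$ is unitary and onto, and it is clearly $K$-equivariant. Formula \eqref{e:raise} says that $\BB Y^+=\mathsf m_Y\BB$. Unitarity of $\pi$ gives $Y^-=-(\bar Y^+)^*$. Hence $\BB$ intertwines the actions of $\fp_\CC$.

Applying $D$ multiplies the $n$-th coefficient of ${}_2F_2$ by $(2c-2)_n/(c-1)_n$, which produces the ${}_3F_3$. In type (Ab) we have $\sigma=a$, and $z^2=0$ on $\EE$, since $z$ is a long root vector and $\varpi$ takes the value $1$ on the coroot of the highest root. Thus $\pi(z)^nu_v=(a)_n\big(2(z\xi,\xi)/|\xi|^2\big)^nu_v$, and \eqref{e:kummer} follows.
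\end{proof}

\section{The unitary inversion operator}

We compose the Poisson transform with the Fourier transform along a translated line. Suppose that $g^{-1}$ maps the line of $x$ to a line that meets $\cC^\circ$. Then all but at most one of its points lie in $\cC^\circ$. Theorems \ref{t:planch} and \ref{t:poisson} give, for $f\in C_c^\infty(\Xi)$,
\begin{equation}\label{e:iter}
\pi(g)f(x)=\kappa\int_\FF\Big(\int_\Xi P\big(g^{-1}\xi(x,t),y\big)f(y)\,d\mu(y)\Big)\psi(t)\,dt .
\end{equation}
It remains to interchange the integrals.

\subsection{The Bessel distribution}
For a compactly supported measure $\phi$ on $\FF$ put $\hat\phi(w)=\int\psi(sw)\,d\phi(s)$. If $\hat\phi(w)=O(|w|^{-dm})$, we define
\begin{equation}\label{e:Phi}
\langle\Phi,\phi\rangle=\int_\FF\chi(t)^{-1}\hat\phi(1/t)\,\psi(t)\,dt .
\end{equation}
The function $\chi(t)^{-1}\hat\phi(1/t)$ is bounded near $0$ and is a symbol at infinity, so the integral makes sense. In particular $\Phi$ is a distribution.

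\begin{proposition}\label{p:Phi}
If $\FF=\RR$, then
\[
\Phi(s)=\begin{cases}
2\pi i^k\big(\cos\frac{\pi(m-k)}2\,\widetilde J_{m-1}-\sin\frac{\pi(m-k)}2\,\widetilde Y_{m-1}\big)(2\sqrt s)&(s>0),\\[2pt]
4i^k\sin\frac{\pi(m+k)}2\,\widetilde K_{m-1}(2\sqrt{-s})&(s<0).
\end{cases}
\]
If moreover $\chi(t)=t^m$ with an integer $m\ge2$, then on all of $\RR$
\[
\Phi=2\pi i^m\Big(1_{s>0}\,\widetilde J_{m-1}(2\sqrt s)-\sum_{l=0}^{m-2}\frac{(-1)^l}{(m-2-l)!}\,\delta^{(l)}\Big).
\]
If $\FF=\CC$, then for $s\neq0$
\[
\Phi(s)=\frac{\pi^2\,|s|^{1-m}}{\sin\pi(m-1)}\Big(|J_{1-m}(\sqrt s)|^2-|J_{m-1}(\sqrt s)|^2\Big),
\]
understood as a limit when $m$ is an integer.
\end{proposition}

\begin{proof}
For a test function $\phi$, \eqref{e:Phi} is entire in $m$. So away from $s=0$ it suffices to treat $m$ near $1$. For $\FF=\RR$, split the integral at $t=0$, substitute $t=\pm\sqrt{|s|}\,e^w$ and apply \eqref{e:H}. The complex formula is the integral representation of Bruggeman and Motohashi \cite[\S12]{BM}.

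If $\chi(t)=t^m$, then $\langle\Phi,\phi\rangle=\int w^{m-2}e^{i/w}\hat\phi(w)\,dw$. Since $e^{i/w}$ is bounded in the lower half-plane, we may move the contour to $\operatorname{Im}w=-1$ and expand $e^{i/w}$ in powers of $1/w$. For $l\ge0$ the power $w^l$ contributes $2\pi i^l\phi^{(l)}(0)$. The power $w^{-l-1}$ contributes $2\pi i\int_0^\infty(is)^l\phi(s)\,ds/l!$. Summing gives the formula.
\end{proof}

\subsection{The inversion on a Jordan cone}
In type (Ab) put $x\cdot y=B(j^{-1}\xi_0(x),\xi_0(y))=-y(\operatorname{Ad}(j^{-1})x)$. This is the trace form of the Jordan algebra.

\begin{theorem}\label{t:inv}
Assume type (Ab). Let $f\in C_c^\infty(\Xi)$ and $x\in\Xi$, and let $\phi_x$ be the push-forward of $f\,d\mu$ under $y\mapsto x\cdot y$. Then $\hat\phi_x(w)=O(|w|^{-dm})$, and
\[
\pi(j)f(x)=\kappa\,\langle\Phi,\phi_x\rangle .
\]
Suppose $k=0$. Let $\varrho=|\xi_0(y)|$, and let $d\omega$ be the $K\cap L$-invariant probability measure on $\{\varrho=1\}\subset\Xi$. Then
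\[
\kappa\,d\mu=\frac{2^{1+2\nu-2r\sigma}\,\Gamma(\sigma)}{\pi^{d/2}\,\Gamma(r\sigma)\,\Gamma(r\sigma-\nu)}\;\varrho^{2r\sigma-1}\,d\varrho\,d\omega .
\]
\end{theorem}

\begin{proof}
The centre of $L$ grades $\EE$ as $\EE_0\oplus\dots\oplus\EE_r$, with $\xi_\infty\in\EE_0$ and $\xi_0(x)\in\EE_1$. The form $B$ pairs $\EE_i$ with $\EE_{r-i}$, and $j$ reverses the grading. Hence
\[
P(j^{-1}\xi(x,t),y)=\chi(t)^{-1}\psi(x\cdot y/t)\qquad(t\neq0).
\]
By Theorem \ref{t:poisson}, $\kappa\chi(t)^{-1}\hat\phi_x(1/t)=u(j^{-1}\xi(x,t))$, where $\cR u=f$. This is bounded, which gives the decay of $\hat\phi_x$. Now \eqref{e:iter} is the asserted formula.

A central element $l\in L$ that scales $\overline\fn$ by $\tau^{-1}$, $\tau>0$, has $\varpi(l)=\tau^{r/2}$. So $\mu$ is homogeneous of degree $rdm$, which is $2r\sigma$ when $k=0$. By \eqref{e:K}, the spherical vector has the transform $2^{1-2\nu}\pi^{d/2}\Gamma(\sigma)^{-1}\widetilde K_\nu(\varrho)$, which lies in $L^1(\mu)$. Its value at $\xi_o$ is $1$. Formulas \eqref{e:poisson} and \eqref{e:mellin} then determine the constant.
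\end{proof}

When $\chi(t)=t^m$, the decay of $\hat\phi_x$ shows that $\phi_x$ has a density of class $C^{m-2}$. By mollification, the formula of Proposition \ref{p:Phi} with its delta terms applies to $\phi_x$.

\subsection{The kernel of a general element}

\begin{theorem}\label{t:kernel}
Let $g\in G$ and $x\in\Xi$. Suppose that $f\in C_c^\infty(\Xi)$ is supported in $\{y:\sM_{11}\det\sM\neq0\}$. Then $\pi(g)f(x)$ is the integral of $f\,d\mu$ against the kernel in Theorem D(2).
\end{theorem}

\begin{proof}
By a partition of unity we may use coordinates $y=(\tau,y')$, $\tau\in\FF^\times$, in which $\xi_0(y)=\tau^{e+1}\eta_0(y')$ and $\xi_1(y)=\tau^e\eta_1(y')$. Here $e=0$ in type (Ab) and $e=1$ in type (He). Put $b_l=B(g^{-1}\xi(x,t),\eta_l(y'))$. Then
\[
P(g^{-1}\xi(x,t),y)=\chi(\tau)^{-e}\chi(b_1)^{-1}\psi(\tau b_0/b_1).
\]
Integrating against $f\,d\mu$ in $\tau$ gives $F(t,y')=\chi(b_1)^{-1}G(y',b_0/b_1)$. The function $G$ is smooth, compactly supported in $y'$, and Schwartz in its second argument. Since $\det\sM\ne0$, the affine functions $b_0,b_1$ of $t$ have no common zero. So $F$ is smooth across $b_1=0$. Since $\sM_{11}\ne0$, it is a symbol of order $-dm$ in $t$, uniformly in $y'$.

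We claim that the inner integral in \eqref{e:iter} equals $\int F(t,y')\,dy'$. In type (Ab) this is Fubini's theorem. In type (He), let $\theta$ be a smooth function that vanishes near $0$ and equals $1$ outside a compact set. The iterated integral of Theorem \ref{t:poisson} is the limit, as $\varepsilon\to0$, of the absolutely convergent integrals with the extra factor $\theta(\tau b_1/\varepsilon)$. On the support of $f$ all $\tau$-derivatives of this factor are bounded uniformly in $\varepsilon$ and $b_1$. So the rapid decay in $b_0/b_1$ is uniform, and dominated convergence in $y'$ proves the claim.

We may now integrate in $t$ before $y'$. Put $t'=t+\sM_{01}/\sM_{11}$; the shift does not depend on $\tau$. Then
\[
P(g^{-1}\xi(x,t),y)\,\psi(t)=\chi(\sM_{11})^{-1}\psi\Big(\frac{\sM_{10}-\sM_{01}}{\sM_{11}}\Big)\;\chi(t')^{-1}\psi\Big(t'+\frac s{t'}\Big),\qquad s=\frac{\det\sM}{\sM_{11}^2}.
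\]
For fixed $y'$, the variable $s$ is a non-zero multiple of $\tau$. So integration in $\tau$ followed by integration in $t'$ is the pairing \eqref{e:Phi} with a test function supported in $\FF^\times$. This proves the theorem.
\end{proof}

\section{Examples: $\fg=\fe_{7(7)}$ and $\fg=\fe_{8(8)}$}

For $\fe_{7(7)}$ in type (Ab), $\Xi$ is the $17$-dimensional cone of rank one elements in the split Albert algebra. Here $r=3$, $m=4$ and $(a,b,c)=(2,3,5)$. Theorem \ref{t:inv} reads
\[
\pi(j)f(x)=\frac1{100800}\int\Psi(x\cdot\varrho\omega)\,f(\varrho\omega)\,\varrho^{11}\,d\varrho\,d\omega,\qquad
\Psi(s)=1_{s>0}\widetilde J_3(2\sqrt s)-\tfrac12\delta+\delta'-\delta''.
\]
The Kummer function in \eqref{e:kummer} is elementary: ${}_1F_1(5;3;w)=e^w(1+\frac23w+\frac1{12}w^2)$.

For $\fe_{8(8)}$ we have $\Xi=\RR^\times\times\RR^{28}$, $m=5$ and $(a,b,c)=(5,3,8)$. At $z=0$, Lemma \ref{l:gen} shows that the spherical vector is proportional to
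\[
|\xi_1|^{-5}\,e^{-i(\xi_0,\xi_1)/|\xi_1|^2}\,\widetilde K_2\big(|\xi_0\wedge\xi_1|/|\xi_1|^2\big),\qquad\xi_i=\xi_i(x).
\]
This is an invariant form of the formula of \cite{KPW,KP}. Replacing the scalar product by $(e^{-2z}\,\cdot\,,\cdot)$ produces all other $K$-finite vectors. In Theorem D(2), $\Phi(s)=-2\pi\widetilde Y_4(2\sqrt s)$ for $s>0$ and $\Phi(s)=4\widetilde K_4(2\sqrt{-s})$ for $s<0$. The same function $\Phi$ occurs for $\fe_{8(-24)}$.

\appendix
\section{Appendix: Special functions and constants}

For $Z=J,Y,K$ we write $\widetilde Z_\nu(x)=(x/2)^{-\nu}Z_\nu(x)$. We use the following classical integrals; see \cite[Chapters 6 and 13]{Wa}. For $\varrho>0$, $\sigma>0$ and $\nu=\sigma-d/2$,
\begin{equation}\label{e:K}
\int_\FF(\varrho^2+|t|^2)^{-\sigma}\psi(\pm t)\,dt=\frac{2^{1-2\nu}\pi^{d/2}}{\Gamma(\sigma)}\,\widetilde K_\nu(\varrho).
\end{equation}
For $s>\max(0,\nu)$,
\begin{equation}\label{e:mellin}
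\int_0^\infty\widetilde K_\nu(\varrho)\,\varrho^{2s-1}d\varrho=2^{2s-2}\,\Gamma(s)\Gamma(s-\nu).
\end{equation}
For $x>0$ and $|\alpha|<1$,
\begin{equation}\label{e:H}
\begin{aligned}
\int_\RR e^{ix\cosh w-\alpha w}dw&=\pi ie^{i\pi\alpha/2}\big(J_\alpha(x)+iY_\alpha(x)\big),\\
\int_\RR e^{ix\sinh w-\alpha w}dw&=2e^{-i\pi\alpha/2}K_\alpha(x).
\end{aligned}
\end{equation}

In the table, the upper block is type (Ab) and the lower block is type (He). In the first row $p\ge q\ge3$, and $p+q\ge8$ is even.

\[
\renewcommand{\arraystretch}{1.15}
\begin{array}{|l|l|c|c|c|c|c|c|}\hline
\fg&\EE&r&m&k&a&b&c\\\hline\hline
\so(p,q)&\text{vector}&2&\frac{p+q}2-2&\frac{p-q}2&\frac p2-1&k+1&\frac p2\\
\so(2r,2r)&\text{half-spin}&r\ge3&2&0&1&r-1&r\\
\fe_{7(7)}&56&3&4&0&2&3&5\\
\so(p,\CC),\ p\ge7&\text{vector}&2&\frac p2-2&0&\frac p2-2&2&\frac{p-1}2\\
\so(4r,\CC)&\text{half-spin}&r\ge3&2&0&2&2r-2&2r-\frac12\\
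\mathfrak{sp}(r,\CC)&\Lambda^r_0\CC^{2r}&r\ge2&\frac12&0&\frac12&\frac r2+1&\frac r2+1\\
\fe_7(\CC)&56&3&4&0&4&6&\frac{19}2\\\hline
\fg_{2(2)}&\fg&&\frac23&1&\frac53&\frac43&2\\
\fe_{6(6)}&\fg&&2&0&2&\frac32&\frac72\\
\fe_{7(7)}&\fg&&3&0&3&2&5\\
\fe_{8(8)}&\fg&&5&0&5&3&8\\
\fe_{6(2)}&\fg&&2&1&3&2&4\\
\fe_{7(-5)}&\fg&&3&2&5&3&6\\
\fe_{8(-24)}&\fg&&5&4&9&5&10\\
\fg_2(\CC)&\fg&&\frac23&0&\frac43&\frac53&\frac52\\
\mathfrak f_4(\CC)&\fg&&\frac32&0&3&\frac52&5\\
\fe_6(\CC)&\fg&&2&0&4&3&\frac{13}2\\
\fe_7(\CC)&\fg&&3&0&6&4&\frac{19}2\\
\fe_8(\CC)&\fg&&5&0&10&6&\frac{31}2\\\hline
\end{array}
\]

\end{document}
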